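# Homological mirror symmetry for K3 surfaces with irrational Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which Kähler K3 surfaces are homologically mirror to a projective, possibly twisted, K3 surface, and we compute the mirror map. The Kähler class may be irrational, and the Lagrangian torus fibration need not have a Lagrangian section. In particular, homological mirror symmetry holds for every real ample class on every projective K3 surface of Picard rank at most 17.

## 1. Introduction

Abouzaid [Ab1, Ab2] embedded the Fukaya category of a smooth Lagrangian torus fibration in a twisted derived category of its mirror. The twist measures the failure to have a Lagrangian section. His motivating example is the K3 surface, where mirror symmetry was known for one Kähler class although $H^2$ has rank 22. His theorems do not apply there, because the fibrations have singular fibres.

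Let $X$ be a complex K3 surface with a Kähler form $\omega$. Let $\Lambda$ be the Novikov field over $\mathbb C$, with variable $t$ and real exponents. Let $D\mathcal F(X,\omega)$ be the split-closed derived Fukaya category. Put
$$H=H^2(X;\mathbb Z),\qquad L=\{x\in H: x\cdot\omega=0\},\qquad N=L^\perp,\qquad r=\operatorname{rk}N .$$
Thus $N$ is the smallest primitive sublattice with $[\omega]\in N_{\mathbb R}$. Write $U$ for the hyperbolic plane.

**Theorem 1.** *The following are equivalent.*

*(a) There are a projective K3 surface $Y$ over $\Lambda$, a class $\alpha\in\operatorname{Br}(Y)$, and a $\Lambda$-linear equivalence $D\mathcal F(X,\omega)\simeq D^b(Y,\alpha)$.*

*(b) $L$ contains a positive definite sublattice of rank two and a nonzero isotropic vector.*

*When these conditions hold:*

1. *For every $(Y,\alpha)$ as in (a), the numerical Grothendieck group is isometric to $L$, and the transcendental lattice is isometric to $U\oplus N$.*
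2. *(Mirror map.) The period point of $(Y,\alpha)$ is obtained by substituting $t^{\omega\cdot\beta}$ for $e^{2\pi i\,\tau\cdot\beta}$ in the Fourier expansions of modular functions for $U\oplus N$.*
3. *One can take $\alpha=1$ if and only if $L$ contains $U$.*
4. *$X$ has a Lagrangian torus fibration with 24 nodal fibres, and the equivalence can be chosen to send a smooth fibre to a skyscraper sheaf.*

If $L=U\oplus M$, then (2) and the derived Torelli theorem [Orl] allow us to take for $Y$ the member at $t^\omega$ of Dolgachev's $M$-polarized mirror family [Dol].

If $X$ is projective of Picard rank at most 17 and $[\omega]\in NS(X)_{\mathbb R}$, then (b) holds by Meyer's theorem. The twist cannot be avoided. For example, let $X$ be the Kummer surface of an abelian surface of Picard rank one, with $[\omega]$ very general in $NS(X)_{\mathbb R}$. All inner products in $L$ are even, so $X$ has a twisted mirror and no untwisted one.

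**Previous results.** Seidel [Sei] treated the quartic. Sheridan and Smith [SS2] treated Greene–Plesser K3 surfaces with ambient Kähler classes. They also formulated the lattice statement $L\cong\operatorname{Num}(Y)$ as a conjecture [SS1, §2.4]. Hacking and Keating [HK] proved mirror symmetry for all integral Kähler classes, which is the case $r=1$, up to an undetermined change of the Novikov variable. According to [Sto, §3], they have announced the existence of an untwisted mirror whenever $L$ contains $U$ and a positive plane. I claim no priority for that case of (b)⇒(a), although it is proved here. A Hodge-theoretic approach to mirror maps is developed in [GPS].

**What is new.** The new results are the twisted case, the converse (a)⇒(b), and the mirror map for all these classes. The last also determines the change of variable in [HK]. We do not identify $D\mathcal F(X,\omega)$ when (b) fails; there one expects a noncommutative or non-algebraic mirror.

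**Method.** The main input is [HK]. The device behind convergence in [Ab1] is Fukaya's observation [Fuk] that tameness is an open condition. We use it to vary $\omega$ rather than the fibre. This puts any finite collection of Lagrangians in a family of $A_\infty$ categories whose generic point is $\omega$. We find one collection that generates, with uniform bounds, at a sequence of rational classes tending to $\omega$. Deformation theory in the style of [Sei] then identifies the generic fibre. Finally, compatibility with all nearby rational rays forces the mirror map to be monomial.

## 2. Conventions and quoted results

### 2.1. Categories

We use the strictly unobstructed Fukaya category [Sei, SS1]. An object is a closed connected graded spin Lagrangian $K$, with a tame almost complex structure $J_K$ that admits no nonconstant holomorphic spheres and no nonconstant discs with boundary on $K$. A generic $J_K$ has this property. The operations count perturbed holomorphic polygons, weighted by $t^{\text{energy}}$. We use these standard facts:

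- $HF^*(K,K)=H^*(K;\Lambda)$, and $\chi(K,K')=-K\cdot K'$.
- Graded symplectomorphisms act on the category.
- The isomorphism class of an object is unchanged by Hamiltonian isotopy, and by moving $J_K$ through structures of the above kind. For a sphere it is independent of $J_K$.

As in [Ab1], objects carry no local systems. When (b) holds, allowing them does not change $D\mathcal F$, by automatic generation [Gan].

Derived categories carry their dg enhancements. We use the following fact repeatedly.

**(G)** *A nonzero smooth and proper full subcategory of $D^b(Y,\alpha)$ split-generates it.*

Indeed, its thick closure is admissible, and $D^b(Y,\alpha)$ is indecomposable with Serre functor $[2]$.

### 2.2. Periods

For a complex twisted K3 surface, let $T(Y,\alpha)$ be the kernel of $\alpha:T(Y)\to\mathbb Q/\mathbb Z$. Let $\operatorname{Num}(Y,\alpha)$ be the numerical Grothendieck group with the form $-\chi$. These lattices are orthogonal complements in an even unimodular lattice of signature $(4,20)$. The Hodge structure on $T(Y,\alpha)$ is a derived invariant [HS].

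For a lattice $T$ of signature $(2,n)$, let $\mathcal P(T)$ be the quotient of its period domain by $O(T)$. A twisted K3 surface over an algebraically closed extension $k$ of $\mathbb C$ spreads out over a complex variety. The very general fibre defines the lattice $T(Y,\alpha)$. The period map is algebraic by Borel's theorem, and defines the *period point* in $\mathcal P(T(Y,\alpha))(k)$. This is again a derived invariant.

Suppose $T=U\oplus N_1$, and let $e,e'$ be the standard basis of $U$. The map $\tau\mapsto e'+\tau-\frac12\tau^2e$ identifies $\{\tau\in N_{1,\mathbb C}:(\operatorname{Im}\tau)^2>0\}$ with the period domain. Functions regular at the cusp $e$ of the Baily–Borel compactification have Fourier expansions in $z^\beta=e^{2\pi i\,\tau\cdot\beta}$, with $\beta\in N_1^\vee$ in the closed positive cone.

If $z\in N_1\otimes\Lambda^\times$ and $(\operatorname{val}z)^2>0$, these expansions converge at $z$. They define a point $u(z)\in\mathcal P(T)(\Lambda)$. For $a\in N_{1,\mathbb R}$, write $t^a$ for the point with $z^\beta=t^{a\cdot\beta}$. Theorem 1(2) says that the period point is $u(t^\omega)$.

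Formally along the fibre over the cusp, a toroidal compactification is the quotient of a toric variety for $N_1\otimes\mathbb G_m$ by $O(N_1)$, acting with finite stabilizers [AMRT]. Hence:

**(P)** *The $\Lambda$-points of $\mathcal P(T)$ that specialize to this cusp are the points $u(z)$. Moreover $u(z)=u(z')$ if and only if $z'\in O(N_1)z$.*

### 2.3. The theorem of Hacking and Keating

A *fibration* will mean a Lagrangian torus fibration $\pi:X\to B\cong S^2$ with 24 singular fibres, each having one focus-focus point. We quote the following from [HK, Theorem 1.2, §§1.3–1.4, and Propositions 3.22, 3.26, 4.23]. We extend scalars to $\Lambda$, which is harmless by [Gan].

**(HK1)** *If the Kähler class $a$ is primitive and integral, then $D\mathcal F\simeq D^b(Y^a)$ for a projective K3 surface $Y^a$. One has $T(Y^a)=U\oplus\mathbb Z\nu$ with $\nu^2=a^2$. The period point is $u(\nu\otimes z_a)$ for some $z_a$ of valuation one.*

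Multiplying $\omega$ by $\kappa$ substitutes $t^\kappa$ for $t$, so this covers all rational classes.

Let $Z$ be a type III Kulikov surface with split mixed Hodge structure. Its dual complex is an integral affine sphere, singular at the vertices of the non-toric components. Splitting the singularities into nodes gives a base $B(Z)$ and a fibration $X(Z)\to B(Z)$ with a Lagrangian section.

**(HK2)** *$X(Z)$ is a Kähler K3 surface with integral class. The equivalence for $X(Z)$ can be chosen so that Lagrangian sections correspond, up to shift, to line bundles, and every line bundle arises in this way.*

## 3. Lagrangian fibrations

**Lemma 3.1.** *Let $(X,\omega)$ be a Kähler K3 surface.*

1. *Every primitive isotropic $f\in L$ is, up to sign, the fibre class of a fibration.*
2. *Every primitive $v\in L$ with $v^2>0$ is, up to sign, the class of an object.*
3. *Every symplectic form sufficiently close to $\omega$ is Kähler for some complex structure.*

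*Proof.* Marked Kähler K3 surfaces with a fixed Kähler class and a fixed orientation of positive three-planes form a connected family. They are therefore symplectomorphic, compatibly with the markings [SS1, §3.2]. By hyperkähler rotation, we may thus assume that $\omega=\operatorname{Re}\Omega$, where $\Omega$ is a holomorphic two-form of class $[\omega]+i\theta$. Here $\theta$ is any class orthogonal to $[\omega]$ and of the same square.

For (1), take $\theta\perp f$ generic. The Picard group is $\mathbb Zf$, so there is a genus one fibration with irreducible fibres. The allowed periods form a maximal totally real submanifold of the period domain of $f^\perp$. A generic one therefore avoids the proper analytic subset where a fibre has a cusp.

For (2), take $\theta\perp v$ generic. The Picard group is $\mathbb Zv$, and $\pm v$ contains a smooth connected curve. This curve is special Lagrangian for $\omega$, hence gradable.

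Part (3) follows from local Torelli, stability of Kähler metrics, and Moser's theorem. ∎

### Translations

Fix a fibration $\pi$ with fibre class $f$, and a smooth section $S_0$ of class $s$. Put $H'=\{f,s\}^\perp$, a unimodular lattice of signature $(2,18)$.

A local one-form $\gamma$ on $B$ generates a fibre-preserving flow. Its time-one map pulls $\omega$ back to $\omega+\pi^*d\gamma$. These maps act transitively on the smooth locus of each fibre. So each smooth section $S$ determines a *translation* $\tau_S$ of $X$, locally of this form, with $\tau_S(S_0)=S$. Translations commute, and
$$\tau_S^*\omega=\omega+\pi^*(S^*\omega-S_0^*\omega).\tag{3.1}$$

Isotopy classes of smooth sections form the group $H^1(B,R^1\pi_*\mathbb Z)\cong H'$ [Gro]. The element $m\in H'$ corresponds to the homology class $s_m=s+m-\frac12m^2f$.

If $\int_S\omega=0$, then $S^*\omega$ is exact, and the flow of a suitable one-form makes $S$ Lagrangian. This works in families. Thus a Lagrangian section persists in any family of fibrations in which its area remains zero.

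The form $\omega^\flat=\omega-\pi^*S_0^*\omega$ is symplectic. It has the same fibration and the same translations, and it makes $S_0$ Lagrangian. Its class is the projection of $[\omega]$ to $H'_{\mathbb R}$. By (3.1), translation by an $\omega^\flat$-Lagrangian section preserves both $\omega$ and $\omega^\flat$.

**Proposition 3.2.** *Suppose $a=[\omega]$ is rational and $S_0$ is Lagrangian. There are an equivalence $D\mathcal F(X,\omega)\simeq D^b(Y)$ and an isometry $a^\perp\cap H'\cong\operatorname{Pic}Y$, written $m\mapsto\mathcal O(m)$, with the following properties up to shifts.*

1. *Lagrangian sections of class $s_m$ go to $\mathcal O(m)$. Smooth fibres go to skyscraper sheaves.*
2. *An isometry $\operatorname{Num}(Y)\cong a^\perp$ sends the class of each Lagrangian to its homology class.*
3. *If the primitive integral multiple of $a$ has square greater than 2, translation by a Lagrangian section of class $s_m$ acts on objects as $\otimes\,\mathcal O(m)$.*

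*Proof.* We first compare $\pi$ with a fibration in (HK2). The translational part of the affine holonomy of $B$ is the cohomology class induced by $[\omega]$, so it is rational. Thus $B$ has a set of rational points, and the eigenlines of its nodes are rational. Slide each node a short distance to a rational point. Triangulate $B$ by rational triangles, with the nodes among the vertices and an edge along the eigenline at each node. After rescaling and subdividing, all triangles are unimodular lattice triangles.

Now apply the standard dictionary of [EF, AET]. A regular vertex gives the toric surface whose fan is its star. A nodal vertex gives a toric surface blown up at the point $-1$ of the boundary curve corresponding to the eigenline. Glue these surfaces along their boundary curves, matching the points $-1$. The result is a type III surface $Z$ with split mixed Hodge structure, and $B(Z)$ differs from $B$ by short nodal slides.

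Away from the nodal fibres, a fibration with a Lagrangian section is $T^*B$ modulo its period lattice. Near a nodal fibre it is determined by an invariant that can be linearly interpolated [VN]. Together with nodal slides [Sym, §6.1], this gives a path of fibrations with Lagrangian sections from $\pi$ to $X(Z)\to B(Z)$.

The path is constant outside the preimages of disjoint discs, each containing one node. So the symplectic class changes by a multiple of $f$. This multiple is zero, because the section stays Lagrangian. Moser's theorem and persistence of sections now transfer (HK2) to $\pi$. Normalize so that $S_0$ goes to $\mathcal O$.

A smooth fibre meets each section once. Its mirror $E$ therefore has $\dim H^*(E\otimes\mathcal L)=1$ for every line bundle $\mathcal L$. By Serre vanishing, $E$ has a single cohomology sheaf, with Hilbert polynomial 1. This is a skyscraper sheaf.

Both $a^\perp\cap H'$ and $\operatorname{Pic}Y$ contain $U$. It follows that sections generate $a^\perp$ and that line bundles generate $\operatorname{Num}(Y)$. Comparing Euler forms gives (2). That isometry takes the point class to $\pm f$, so it induces the isometry with $\operatorname{Pic}Y$ and gives (1).

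For (3), compose the translation with $\otimes\,\mathcal O(-m)$. The result fixes every line bundle up to shift. As above, it sends points to shifted points. It is therefore a shift of an automorphism of $Y$ acting trivially on $\operatorname{Pic}Y$. On the rank three lattice $T(Y)$ this automorphism acts by $\pm1$. The sign is $+$, because the discriminant group is cyclic of order greater than two. By the Torelli theorem the automorphism is trivial. ∎

### Rational approximations

Now assume (b) and $r\ge2$. Choose a primitive isotropic $f\in L$ and a fibration as in Lemma 3.1. The lattice $M=L\cap H'\cong(L\cap f^\perp)/f$ has signature $(1,\rho-1)$, where $\rho=20-r$.

Every class in $N_{\mathbb R}$ has a representative that vanishes near the singular fibres and restricts to zero on every fibre. To see this, subtract a primitive near each singular fibre, and then subtract the differential of a smooth family of fibrewise primitives. Adding small forms of this kind to $\omega$ gives a smooth family $\omega_b$, for $b\in N_{\mathbb R}$ near $[\omega]$, for which $\pi$ remains a fibration.

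For $m\in M$, choose $\omega_b^\flat$-Lagrangian sections $S_m(b)$ of class $s_m$, smoothly in $b$. Let $\tau_m(b)$ be the corresponding translations. They preserve $\omega_b$.

**Proposition 3.3.** *There are $h\in M$, rational classes $a_j\to[\omega]$ in $N_{\mathbb R}$, equivalences $D\mathcal F(X,\omega_{a_j})\simeq D^b(Y_j)$, and primitive isometric embeddings $M\subset\operatorname{Pic}Y_j$, such that:*

- *$\mathcal O(h)$ is very ample;*
- *$\tau_m(a_j)$ acts as $\otimes\,\mathcal O(m)$, and smooth fibres go to skyscrapers, up to shifts;*
- *$\operatorname{Num}(Y_j)\cong a_j^\perp$, compatibly with homology classes.*

*Proof.* **Classes admitting a Lagrangian section are dense.** The lattice $N$ is nondegenerate, so it projects injectively to $H'$. Let $N^\flat$ be the saturation of the image. Each $x\in N^\flat$ has a unique lift $x+c(x)f\in N_{\mathbb Q}$, and this lift lies in $N$ exactly when $c(x)\in\mathbb Z$. In a suitable basis of $N^\flat$, the image of $N$ is therefore defined by a condition $d\mid x_1$.

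Since $r\geq2$, the primitive vectors $x\in N^\flat$ with $d\mid x_1$ span a dense set of rays. The lift $a\in N$ of such a vector satisfies $a\cdot H'=\mathbb Z$. So $a\cdot s_m=0$ for some $m$.

For $a$ near $[\omega]$ on such a ray, $\omega_a$ has a Lagrangian section. By (3.1), a translation identifies $\omega_a$ with $\omega_a^\flat$. It commutes with all $\tau_m(a)$. Since $[\omega]$ is irrational, the hypothesis of Proposition 3.2(3) holds for $a$ close enough to $[\omega]$. That proposition now gives everything except ampleness.

**A uniform ample class.** Choose $g\in M$ with $g^2>0$, orthogonal to no root of $M$. Perturb $S_{2g}([\omega])$ to be transverse to $S_0$. Transversality persists for nearby $a$. So on the mirrors
$$h^1(\mathcal O(\pm2g))\le C,$$
with $C$ independent of $a$. On a given mirror, change the sign of $g$ if necessary so that it lies in the positive cone.

Let $\delta$ be an effective root with $g\cdot\delta<0$, represented by a divisor $D$. The class $\delta-2g$ has positive square and negative product with $g$, so it is not effective. Hence $H^2(\mathcal O(2g-\delta))=0$, and
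$$C\ \ge\ h^1(\mathcal O_D(2g))\ \ge\ -\chi(\mathcal O_D(2g))\ =\ 2|g\cdot\delta|-1 .$$

So every effective root with $g\cdot\delta\le0$ satisfies $\delta^2=-2$, $a\cdot\delta=0$, and a uniform bound on $|g\cdot\delta|$. The vector $g$ and the projection of $a$ span a positive plane in $H'_{\mathbb R}$, varying in a compact family. These roots therefore lie in a fixed finite set $\Delta$. After restricting to $a$ closer to $[\omega]$, we may discard the elements of $\Delta$ not orthogonal to $\omega$. Then $\Delta\subset M$, and no root of the Picard lattice is orthogonal to $g$.

If $g$ is not nef, reflect it in a $(-2)$-curve on which it is negative. The effective roots negative on the new class are the reflections of the remaining ones negative on $g$. They still lie in $M$, and there is one fewer. After at most $|\Delta|$ steps we reach a nef class in $M$ orthogonal to no root, hence ample.

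Only finitely many classes can result from this process. So one of them occurs along a sequence $a_j\to[\omega]$. Let $h$ be three times this class; it is very ample by Saint-Donat's theorem. ∎

## 4. Fukaya categories in families

Let $K_0,\dots,K_n$ be objects, put in general position by Hamiltonian isotopies. Let $V$ be a regular neighbourhood of their union. The form $\omega|_V$ is exact, and $H^1(V)\to\bigoplus H^1(K_i)$ is onto. So there is a primitive $\theta$ on $V$ that is exact on each $K_i$. Put
$$w_0=[\omega,\theta]\in H^2(X,V;\mathbb R).$$

Let $W$ be a rational subspace containing $w_0$. Write $\bar w$ for the image of $w\in W$ in $H_{\mathbb R}$. Represent $w$, linearly, by a closed form $\eta_w$ vanishing on $V$, and set $\omega'_w=\omega+\eta_{w-w_0}$.

Let $\sigma$ be a cone spanned by a basis $e_1,\dots,e_p$ of $W$ consisting of integral classes, with $w_0$ in its interior. Put
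$$R=\mathbb C[[q_1,\dots,q_p]][(q_1\cdots q_p)^{-1}],\qquad q^\beta=\prod_i q_i^{e_i(\beta)} .$$
An interior point $w$ of $\sigma$ defines $\operatorname{ev}_w:R\to\Lambda$ by $q^\beta\mapsto t^{w(\beta)}$. This map is injective if $w$ lies in no rational hyperplane of $W$. Write $F$ for the fraction field of $R$.

**Lemma 4.1.** *If $\sigma$ is narrow enough, there is an $A_\infty$ category $\mathcal A$ over $R$, with finite free morphism complexes, having the following property. For $w$ near $w_0$, the category $\mathcal A(w)=\mathcal A\otimes_{\operatorname{ev}_w}\Lambda$ is the full subcategory of $\mathcal F(X,\omega'_w)$ on the objects $(K_i,J_{K_i})$.*

*Proof.* Choose a compact convex neighbourhood of $w_0$ on which $\omega'_w$ tames every $J_{K_i}$. Choose the $e_i$ on rays through this neighbourhood. The almost complex structures tamed by all these forms are an open set. This set is contractible, since the Cayley transform centred at $J_{K_0}$ makes it convex.

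Choose all Floer and perturbation data with almost complex structures in this set and Hamiltonian terms supported in $V$. This allows transversality, since every polygon maps a neighbourhood of its boundary into $V$. All the forms agree on $V$. So the generators, moduli spaces and signs are independent of $w$.

A polygon has a class $\beta\in H_2(X,V)$. By Stokes's theorem, its $\omega'_w$-energy is $w(\beta)$ plus a signed sum of actions of its asymptotic chords. Rescaling the generators removes those terms.

Define $\mathcal A$ by counting polygons with weight $q^\beta$. Fix the asymptotics and apply Gromov compactness to the form on the ray of $e_i$. It shows that only finitely many rigid polygons have $e_i(\beta)$ below a given bound. So each structure constant lies in $R$. ∎

For the rest of this section, $W$ is the *smallest* rational subspace containing $w_0$. Then $W$ maps onto $N_{\mathbb R}$, and $\operatorname{ev}_{w_0}$ is injective. Let $\mathcal R$ be the union of the rings $R$, as $\sigma$ narrows and the $e_i$ are replaced by multiples.

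**Lemma 4.2.** *After narrowing $\sigma$, any nonzero $c\in\mathcal R$ is a monomial times a unit of $\mathbb C[[q_1,\dots,q_p]]$. In particular $\operatorname{ev}_w(c)\ne0$ for $w$ near $w_0$. The ring $\mathcal R$ is an algebraically closed field.*

*Proof.* A unique exponent $\beta_0$ of $c$ minimizes $w_0(\beta)$. On a fixed small neighbourhood of $w_0$, the inequality $w(\beta)>w(\beta_0)$ holds for all but finitely many of the other exponents. On a smaller neighbourhood it holds for all of them. This proves the first claim.

So $\mathcal R$ is a valued field. Its valuation ring is a filtered union of complete local rings, hence henselian. Its residue field is $\mathbb C$ and its value group is divisible. It is therefore algebraically closed. ∎

Such fields of Puiseux series go back to McDonald [McD].

**Lemma 4.3.** *Suppose $\operatorname{Perf}\mathcal A_k$ is the derived category of a twisted projective K3 surface, for some field $k\supset F$. After narrowing $\sigma$, there is a smooth projective family $(\mathcal Y,\alpha)$ of twisted K3 surfaces over $R$ such that $\operatorname{Perf}\mathcal A_{k'}\simeq D^b(\mathcal Y_{k'},\alpha)$ for every field $k'$ over $R$.*

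*Proof.* Smoothness descends along field extensions, so $\mathcal A_F$ is smooth and proper. Smooth and proper dg algebras are homotopically finitely presented [TV]. Hence the following data are defined over a finitely generated $F$-subalgebra of $k$:

- the twisted surface and the images $E_i$ of the $K_i$;
- the quasi-isomorphism between $\mathcal A$ and the subcategory on the $E_i$;
- the finitely many cones and retractions that build a generator from the $E_i$.

This subalgebra has an $F$-homomorphism to the algebraically closed field $\mathcal R$. So such data exist over $\mathcal R$. By the same finiteness, now applied to the endomorphism algebra of $\bigoplus E_i$, they exist over some $R$. ∎

## 5. A deformation result

**Proposition 5.1.** *Let $Y_0$ be a projective K3 surface over $\Lambda$. Let $M\subset\operatorname{Pic}Y_0$ be a primitive sublattice of rank $\rho$ containing an ample class. Let $E_0,\dots,E_n$ split-generate $D^b(Y_0)$, with $\operatorname{Ext}^{<0}(E_i,E_i)=0$ and $\operatorname{Hom}(E_i,E_i)=\Lambda$. Suppose that $d=\operatorname{rk}E_0>0$ and that the Mukai vectors of the $E_i$ span*
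$$\mathbb Q\,v(E_0)\oplus(0,M_{\mathbb Q},0)\oplus\mathbb Q\,(0,0,1).\tag{5.1}$$
*Let $A$ be the full subcategory on the $E_i$. Let $\mathcal B$ be an $A_\infty$ category over $\Lambda[[x_1,\dots,x_p]]$, with finite free morphism complexes, whose reduction is quasi-isomorphic to $A$.*

*Then there are a projective deformation $\mathcal Y$ of $(Y_0,M)$ over this ring, a Brauer class $\alpha$ with $\alpha^d=1$, and $\alpha$-twisted perfect complexes $\mathcal E_i$ lifting the $E_i$, such that $\mathcal B$ is quasi-isomorphic to the full subcategory on the $\mathcal E_i$.*

*Proof.* **A geometric family.** Deformations of $(Y_0,M)$ are unobstructed, with tangent space $M^\perp\subset H^1(T_{Y_0})$ of dimension $20-\rho$. The $\mu_d$-gerbe of $d$-th roots of $\det E_0$ extends uniquely to every deformation. Let $\mathcal N$ be the tautological root, and regard $E_i$ as the twisted complex $E_i'=E_i\otimes\mathcal N^{-1}$. By (5.1), $(\det E_i')^d$ lies in $M$. So the determinant is unobstructed.

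The trace of the obstruction to lifting a perfect complex is the obstruction to lifting its determinant [LO]. Here the trace $\operatorname{Ext}^2(E_i,E_i)\to H^2(\mathcal O)$ is an isomorphism, by Serre duality. So each $E_i'$ is unobstructed.

We obtain a versal deformation of $(Y_0,M,E'_0,\dots,E'_n)$ over a power series ring $Q$. Its tangent space $T_Q$ is an extension of $M^\perp$ by $\bigoplus\operatorname{Ext}^1(E_i,E_i)$. The surface algebraizes because $M$ contains an ample class. The complexes algebraize by Grothendieck existence [Lie], applied on a Severi–Brauer scheme. Their morphism complexes give a deformation of $A$ over $Q$.

**Its Kodaira–Spencer map is onto.** First-order deformations of $A$ with fixed objects are classified by $H^2(CC^{\ge1}(A))$, where $CC^{\ge1}$ denotes Hochschild cochains of positive length. There is an exact sequence
$$\bigoplus_i\operatorname{Ext}^1(E_i,E_i)\to H^2(CC^{\ge1}(A))\to HH^2(Y_0)\xrightarrow{\ o\ }\bigoplus_i\operatorname{Ext}^2(E_i,E_i).$$
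The image of the first map comes from deforming the objects on the fixed surface, so it is reached by $T_Q$.

The map $o$ is Serre dual to the Chern character $\bigoplus\operatorname{Hom}(E_i,E_i)\to HH_0(Y_0)$. The Euler form is nondegenerate on (5.1), so $o$ has rank at least $\rho+2$. Since $\dim HH^2(Y_0)=22$, we get $\dim\ker o\le20-\rho$.

It remains to show that the induced map $M^\perp\to\ker o$ is injective. Suppose $\xi$ maps to zero. After changing the lifts of the objects, the corresponding deformation of $A$ over $\Lambda[\epsilon]$ is trivial. The lifts still generate. So we obtain an equivalence between the twisted category of $Y_\xi$ and that of the trivial deformation, reducing to the identity. Its Fourier–Mukai kernel [BFN] is a deformation of $\mathcal O_\Delta$. It is therefore a twisted line bundle on a flat deformation of the diagonal, which is the graph of an isomorphism. Hence $\xi=0$.

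**Conclusion.** By homological perturbation, put $\mathcal B$ and the family over $Q$ on the graded spaces $\operatorname{Ext}^*(E_i,E_j)$, with the same reduction. We construct $Q\to\Lambda[[x]]$ order by order. Suppose the pulled-back structure agrees with $\mathcal B$ modulo $(x)^k$. Their difference in order $k$ is a cocycle in $CC^{\ge1}(A)$. By surjectivity, we can remove it by changing the homomorphism and making a gauge transformation, both in order $k$. These corrections converge $(x)$-adically. ∎

## 6. Construction of the equivalence

We prove (b)⇒(a), part (4), and the "if" direction of (3). If $r=1$, then $L$ contains $U$, and Lemma 3.1 and Proposition 3.2 apply after rescaling. So assume $r\ge2$, and use the notation of Proposition 3.3.

By Lemma 3.1 there is an object $K_0$ with $K_0\cdot f\ne0$. If $L$ contains $U$, choose $f\in U$. Then some $s_m$ lies in $L$, and we take $K_0$ to be a Lagrangian section.

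Let $m_0,\dots,m_{n-1}$ consist of $0,h,2h$ and a basis of $M$. Put $K_i=\Phi_i(K_0)$, with $J_{K_i}=(\Phi_i)_*J_{K_0}$. Here $\Phi_0$ is the identity, and the other $\Phi_i$ are Hamiltonian perturbations of $\tau_{m_i}([\omega])$ achieving general position. Let $K_n$ be a smooth fibre, also perturbed. Form $\mathcal A$, with $W$ minimal. Choose rational $w_j\to w_0$ with $\bar w_j=a_j$.

### Step 1. The rational fibres

*For large $j$, the objects of $\mathcal A(w_j)$ correspond in $D^b(Y_j)$, up to shifts, to complexes $E\otimes\mathcal O(m_i)$ and a skyscraper sheaf, where $\operatorname{rk}E\neq0$.*

For $w\in W$, let $w^{(i)}$ be its image in $H^2(X,K_i)$. The equation $\Phi_i^*w^{(i)}=w^{(0)}$ is rational and linear, and it holds for $w_0$. By minimality it holds on all of $W$. Thus
$$\Phi_i^*\omega'_w-\omega'_w=d\gamma_w,$$
where $\gamma_w$ is linear in $w-w_0$ and vanishes near $K_0$.

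Moser's argument gives a small isotopy $\psi_s$, equal to the identity near $K_0$, such that $\Phi_i\psi_1$ preserves $\omega'_w$. The structures $(\Phi_i\psi_s)_*J_{K_0}$ are tame, and admit no nonconstant spheres or discs on $K_i$. So $\Phi_i\psi_1$ takes $(K_0,J_{K_0})$ to an object isomorphic to $(K_i,J_{K_i})$.

Identify $\omega'_w$ with $\omega_{\bar w}$ by another small Moser isotopy. Then $\Phi_i\psi_1$ becomes $C^1$-close to a Hamiltonian perturbation of $\tau_{m_i}(\bar w)$. Since $H^1(X)=0$, it is Hamiltonian isotopic to $\tau_{m_i}(\bar w)$. Proposition 3.3 gives the claim, with $\operatorname{rk}E=\pm K_0\cdot f$.

These objects split-generate. Indeed, $\mathcal O,\mathcal O(h),\mathcal O(2h)$ do. So their thick closure contains $E\otimes E^\vee\otimes G$ for every $G$, and $G$ is a summand of this complex.

### Step 2. Smoothness

Generation is not an open condition in families, so we need a uniform bound. Under the equivalence of Step 1, the diagonal bimodule of $\mathcal A(w_j)$ corresponds to $\mathcal O_\Delta$.

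The surfaces $(Y_j,\mathcal O(h))$ lie in a bounded family. Hence there are integers $k_0,\dots,k_4$, independent of $j$, and exact sequences
$$G_4\to\cdots\to G_0\to\mathcal O_\Delta\to0,$$
where $G_i$ is a sum of copies of $\mathcal O(-k_ih)\boxtimes\mathcal O(-k_ih)$. Since $\operatorname{Ext}^5$ between sheaves vanishes on $Y_j\times Y_j$, the sheaf $\mathcal O_\Delta$ is a summand of the complex $G_\bullet$.

Choose three sections of $\mathcal O(h)$ with no common zero. Their Koszul complex builds $\mathcal O(kh)$ from any three consecutive powers, in a number of steps depending only on the exponents. Now tensor with $E^\vee\boxtimes E$, and split $\mathcal O_\Delta$ off $\Delta_*(E^\vee\otimes E)$. We conclude that the diagonal bimodule is a summand of an object built from sums of shifted Yoneda bimodules by at most $\ell$ cones, with $\ell$ independent of $j$.

Let $B_\ell$ be the part of length at most $\ell$ of the bar resolution of the diagonal $\mathcal A$-bimodule $\Delta$. Let $\iota:B_\ell\to\Delta$ be the augmentation. Over a field, the successive maps between the cones of these augmentations vanish on cohomology. By the ghost lemma [Rou], $\iota$ therefore has a homotopy section at every $w_j$.

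A homotopy section is a solution $(g,g')$ of
$$\partial g=0,\qquad \iota g-\mathrm{id}=\partial g'.$$
This is a system of linear equations with coefficients in $R$, each involving finitely many unknowns. If it had no solution over $F$, a finite $R$-linear combination of the equations would read $0=c$ with $c\ne0$. By Lemma 4.2, $\operatorname{ev}_{w_j}(c)\neq0$ for large $j$, a contradiction.

So the diagonal of $\mathcal A_F$ is a summand of the perfect bimodule $B_\ell$. Thus $\mathcal A_F$ and $\mathcal A(w_0)$ are smooth.

### Step 3. Generation

Let $K'$ be any other object. Repeat the construction with $K'$ added, obtaining $\mathcal A\subset\mathcal A'$. Steps 1 and 2 apply unchanged to $\mathcal A$.

Since $\mathcal A_F$ is smooth and proper, $\operatorname{Perf}\mathcal A_F$ is admissible in $\operatorname{Perf}\mathcal A'_F$. Let $C$ lie in its right orthogonal. After narrowing $\sigma$, the object $C$ is defined over $R$. By Lemma 4.2, its morphism spaces with itself and with the $K_i$ have their generic dimensions at $w_j$, for large $j$. There $C$ is orthogonal to a set of generators, so it vanishes. Hence $C=0$.

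Extending scalars along $\operatorname{ev}_{w_0}$ shows that $K'$ is split-generated by the $K_i$. Therefore
$$D\mathcal F(X,\omega)=\operatorname{Perf}\mathcal A(w_0).$$

### Step 4. Identification

Fix a large $j$ and consider the Taylor expansion
$$R\to\Lambda[[x_1,\dots,x_p]],\qquad q_i\mapsto\operatorname{ev}_{w_j}(q_i)\,e^{x_i}.\tag{6.1}$$
This map is injective. Indeed, each power of $t$ receives contributions from finitely many monomials, and distinct exponentials are linearly independent.

By Step 1, Proposition 5.1 applies to $\mathcal B=\mathcal A\otimes_R\Lambda[[x]]$, after shifting $E$ to have positive rank. Over $k=\operatorname{Frac}\Lambda[[x]]$, it embeds $\mathcal A_k$ fully faithfully in $D^b(\mathcal Y_k,\alpha)$. By Step 2 and (G), the image split-generates. Lemma 4.3 and Step 3 now give (a).

A deformation of a skyscraper sheaf is a skyscraper sheaf, and we retain this property when spreading out. This gives (4). If $K_0$ is a section, then $d=1$, so $\alpha=1$. ∎

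## 7. The mirror map and the converse

**Proposition 7.1.** *Assume (a) and $r\geq2$. Then $T(Y,\alpha)\cong U\oplus N$, and the period point is $u(t^\omega)$.*

*Proof.* Finitely many objects split-generate $D\mathcal F(X,\omega)$. Form $\mathcal A$ for these objects, with $W$ minimal, and take the family over $R$ given by Lemma 4.3. Let $T_1$ be its generic transcendental lattice, and let $y\in\mathcal P(T_1)(\mathcal R)$ be its period point. By derived invariance, $T(Y,\alpha)\cong T_1$, with period point $\operatorname{ev}_{w_0}y$.

**Rational specializations.** Let $w$ be rational and near $w_0$. Write $\bar w=\kappa a$, with $\kappa>0$ and $a\in N$ primitive. By Lemma 3.1(3), (HK1) and (G), the fibre at $w$ is derived equivalent to the Hacking–Keating mirror for $\bar w$. The transcendental part of $\operatorname{ev}_wy$ is therefore a primitive sublattice $U\oplus\mathbb Z\nu_w\subset T_1$. The summand $U$ splits off $T_1$, and for this splitting
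$$\operatorname{ev}_wy=u(\nu_w\otimes z_w),\qquad\nu_w^2=a^2,\qquad\operatorname{val}z_w=\kappa.\tag{7.1}$$

Apply Lemma 4.2 to projective coordinates of $y$. It shows that $\operatorname{ev}_wy$ specializes to the same point of the Baily–Borel compactification for all $w$ near $w_0$. So all these splittings define the same cusp, and they are conjugate under $O(T_1)$. We may thus fix one splitting $T_1=U\oplus N_1$ in (7.1). By (P), $\operatorname{ev}_{w_0}y=u(z)$ for some $z$.

**The coordinates of $z$ lie in $\mathcal R$.** Consider the point of a projective toroidal compactification to which $y$ specializes. By Lemma 4.2, its local ring maps by a local homomorphism to some $\mathbb C[[q_1,\dots,q_p]]$. So does its completion. The completed local ring of the toric chart is finite over that completion, and it contains monomials whose exponents generate $N_1^\vee$. The coordinates of $z$ are therefore algebraic over $\mathcal R$, and so lie in $\mathcal R$.

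After narrowing $\sigma$, we can write
$$z=c\cdot q^\lambda\cdot\exp(\varphi).$$
Here $c\in N_1\otimes\mathbb C^\times$, the map $\lambda:W_{\mathbb Q}\to N_{1,\mathbb Q}$ is linear, and $\varphi$ is a power series with coefficients in $N_{1,\mathbb C}$ and no constant term.

For narrow $\sigma$, the Fourier expansions defining $u(z)$ converge $q$-adically. The identity $y=u(z)$ holds after applying the injective map $\operatorname{ev}_{w_0}$, so it is an identity of series. We may therefore evaluate it at $w$. By (P) and (7.1), after moving $\nu_w$ by $O(N_1)$,
$$\lambda(w)=\kappa\nu_w,\qquad c\in\nu_w\otimes\mathbb C^\times,\qquad\operatorname{ev}_w\varphi\in\nu_w\otimes\Lambda.\tag{7.2}$$

**The map $\lambda$.** The first equation gives $\lambda(w)^2=\bar w^2$ on a Zariski dense set, hence identically. The image of $\lambda$ is a subspace of a Lorentzian space containing a positive vector, so it is nondegenerate. Hence $\lambda$ kills the kernel of $W\to N_{\mathbb R}$. It descends to a map $N_{\mathbb Q}\to N_{1,\mathbb Q}$ that preserves the forms.

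This map takes the primitive vectors of $N$ in an open cone to primitive vectors of $N_1$. The cone contains a basis of $N$, so $\lambda(N)\subset N_1$. Since $r\ge2$, the cone contains a primitive vector in every nonzero residue class modulo any prime. So $\lambda$ is injective modulo every prime, and is a primitive embedding.

**The corrections vanish.** Let $a,a'$ be two members of a basis of $N$ in the cone. The subtori $\lambda(a)\otimes\mathbb C^\times$ and $\lambda(a')\otimes\mathbb C^\times$ intersect trivially. By (7.2), $c=1$.

Suppose $\varphi\ne0$. Its leading term $\varphi_\beta q^\beta$ is the same for all $w$ near $w_0$. By (7.2), $\varphi_\beta$ is proportional to $\lambda(w)$ for all such rational $w$. This is impossible for $r\ge2$.

Thus the period point is $u(t^{\lambda(\omega)})$. Any vector of $N_1$ orthogonal to $\lambda(N)$ is a Hodge class for this period. A transcendental lattice contains no nonzero Hodge class, so $N_1=\lambda(N)$. ∎

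### End of the proof for $r\geq2$

Assume (a). By Proposition 7.1, $N$ has signature $(1,r-1)$. So $L$ has signature $(2,20-r)$.

The lattices $L$ and $\operatorname{Num}(Y,\alpha)$ are the complements of $N$ and $U\oplus N$ in even unimodular lattices. They have the same signature and discriminant form, so they lie in the same genus [Nik]. The point class is isotropic, so $L$ has a nonzero isotropic vector by the Hasse–Minkowski theorem. This proves (b).

Now use the equivalence constructed in §6. Specialization at $w_j$ embeds $\operatorname{Num}(Y,\alpha)$ isometrically in $\operatorname{Num}(Y_j)=a_j^\perp$. The image contains the classes $[K_i]$. By Step 1 these span a space of dimension $\rho+2$, which must be $L_{\mathbb Q}$. The image has the same rank and discriminant as $L$, so it equals $L$.

This proves (1), and Proposition 7.1 gives (2). If $\alpha=1$, then $L\cong U\oplus\operatorname{Pic}Y$, which completes (3).

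### End of the proof for $r=1$

Here (a), (b), (1), (3) and (4) follow from (HK1) and §3. Only the mirror map remains.

Rescale so that $a=[\omega]$ is primitive, and take $Y$ as in Proposition 3.2. Choose a very ample $h\in a^\perp\cap H'$. Choose a primitive rank two lattice $N'\subset H'\cap h^\perp$ containing $a$, and put $M=H'\cap N'^\perp$.

Apply Lemma 4.1 to the Lagrangian sections indexed by $0,h,2h$ and a basis of $M$. Take for $W$ the preimage of $N'_{\mathbb R}$. Expand at $w_0$ as in (6.1). Proposition 5.1 gives a deformation $\mathcal Y$ of $(Y,M)$ over $\Lambda[[x]]$. The objects deform to line bundles, including three consecutive powers of a very ample one. Hence
$$\operatorname{Perf}\mathcal A_k\simeq D^b(\mathcal Y_k),\qquad k=\operatorname{Frac}\Lambda[[x]].$$
In particular $\mathcal A_F$ is smooth.

Substituting $q^\beta$ for $z^\beta$ defines an $R$-point $y_R$ of the Baily–Borel compactification of $\mathcal P(U\oplus N')$. Choose $w$ near $w_0$ with $\operatorname{ev}_w$ injective. The form $\omega'_w$ is Kähler, satisfies (b), and has $r=2$. By the case already proved and (G), $\operatorname{Perf}\mathcal A(w)$ has period point $\operatorname{ev}_w(y_R)$.

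Pass to a common extension of $k$ and $\Lambda$ over $F$. Derived invariance shows that the period point of $\mathcal Y_k$ is $y_R$. The compactification is separated, so the period map of $M^\perp$ in the family $\mathcal Y$ agrees with $y_R$ over all of $\Lambda[[x]]$.

At $x=0$ this gives the point $u(t^a)$ for $U\oplus N'$. Its transcendental part is $U\oplus\mathbb Za$, again with period point $u(t^a)$. This is (2), and Theorem 1 is proved. ∎
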